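\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\AC}{AC}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fd}{\mathfrak{d}}
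\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Multiplicity theorems and the twisted moment map]{Multiplicity theorems for archimedean zeta integrals and the twisted moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over archimedean fields, the multiplicity problem behind a local functional equation is controlled by a fiber of a twisted moment map. If this fiber lies over the open orbit, then for a general value of the complex parameter every equivariant functional on that orbit has a unique equivariant extension, and the extension is meromorphic. The algebraic subgroup, its character and the inducing representation are arbitrary, and there may be infinitely many orbits. We also obtain vanishing and finiteness theorems for multiplicities. The proofs use reduction modulo $p$. We give applications to the generalized doubling method for all real and complex classical groups, to global unfolding, and to Fourier coefficients along arbitrary unipotent subgroups.
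\end{abstract}
\maketitle

An integral representation of an automorphic $L$-function produces, at each place, a functional on an induced representation $V(s,\rho)$ of a reductive group $H$, which transforms by a character $\chi$ under a subgroup $D$. To define a $\gamma$-factor one needs to know that such functionals are unique for general $s$. For the generalized doubling integrals of \cite{CFGK,CFK} this was proved by Gourevitch and Kaplan \cite{GK}. Like earlier proofs for other integrals (e.g., \cite{Sou}), theirs examines the orbits of $D$ on a flag variety and finds, for each orbit except the open one, a reason for it to carry no functional. Here we prove a general theorem of this kind over archimedean fields. Its only hypothesis is that certain algebraic equations have no solution.

Let $H$ be a real or complex reductive group, or a finite cover of one. Let $P$ be a parabolic subgroup with Levi part $M$, let $\rho$ be a Casselman--Wallach representation of $M$, and let $\nu$ be an algebraic character of $M$. Denote by $V(s,\rho)$ the representation induced from $|\nu|^s\rho$. Let $D$ be any algebraic subgroup of $H$, let $\chi$ be any character of $D$, and let $\psi\in\fd^*$ be the additive part of $d\chi$. Any other representation appearing in an integral can be absorbed into $\rho$, by adding direct factors to $H$.

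Two invariants of these data are used. One is the annihilator variety $\cV=\cV(\rho)$, a closed union of complex nilpotent orbits. The other is the countable field $\K\subset\C$ generated by the infinitesimal characters of $\rho$ and the exponents of $\chi$. For $t\in\C$, we say that a point $x$ of the complex flag variety $\bX=\bP\backslash\bH$ is \emph{$t$-relevant} if there is $\eta\in\fh^*$ such that
\begin{align}\label{eq:relevant}
\eta|_{\fp_x}\in\cV_x+t\,d\nu_x,\qquad\eta|_{\fd}=\psi.
\end{align}
Here $\fp_x$ is the Lie algebra of the stabilizer of $x$, and the subscript denotes transport to $x$. The solutions $(x,\eta)$ form the fiber over $\psi$ of a twisted moment map. For a closed $\bD$-stable subvariety $\bZ\subset\bX$, let $V^{\circ}(s,\rho)$ be the closure of the space of sections that vanish near $\bZ$.

\begin{theo}\label{theorem A}(see Theorem~\ref{theorem:main})
Suppose that $\bZ$ has no $t$-relevant point with $t\ne0$. Then for every $s\notin\K$, restriction is an isomorphism
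\begin{align*}
\Hom_D(V(s,\rho),\chi)\longrightarrow\Hom_D(V^{\circ}(s,\rho),\chi).
\end{align*}
Every holomorphic family of functionals on the right extends to a meromorphic family on the left, whose poles belong to $\K$. If instead $\bZ$ has no $0$-relevant point, both statements hold with $\K$ replaced by the empty set.
\end{theo}

When the complement of $\bZ$ is a single orbit, the space on the right is computed by Frobenius reciprocity. The theorem then gives the exact multiplicity and the meromorphic continuation of the local integral, and also the functional equation if this multiplicity is $1$ (Corollary~\ref{coro:functional equation}). The same method yields the following result on a single representation.

\begin{theo}\label{theorem B}(see \S~\ref{finite multiplicities})
Let $\pi$ be a Casselman--Wallach representation of $H$, and put $\Lambda=\{\eta\in\cV(\pi):\eta|_{\fd}=\psi\}$. If $\Lambda$ is empty, then $\Hom_D(\pi,\chi)=0$. If $\Lambda$ meets each nilpotent orbit in an isotropic subvariety, for example if it is a finite union of $\bD$-orbits, then $\Hom_D(\pi,\chi)$ is finite dimensional.
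\end{theo}

The condition \eqref{eq:relevant} is the one suggested by the orbit method. The difficulty is that it is not homogeneous, so that passing to principal symbols erases both $\psi$ and $t$. We pass instead to characteristic $p$. There the elements $Y^p-Y^{[p]}$ of the enveloping algebra are central, and every finitely generated module has a support in the dual of the Lie algebra, with no grading involved. An additive character $\psi$ is supported at $\psi$, and the character $s\,d\nu$ is supported at $t\,d\nu$, where $t^p=s^p-s$. We choose the reduction so that the generators of $\K$ are mapped into $\Fp$, while $s$ is not. The equations that appear are then exactly \eqref{eq:relevant}, with $t\ne0$.

A second difficulty is that $D$ may have infinitely many orbits. In the appendix to \cite{GK}, Aizenbud and Gourevitch extend the theorem of Kolk and Varadarajan \cite{KV} and deduce the vanishing of distributions from vanishing at each point, provided that the action extends to a larger group with finitely many orbits. We need no such assumption, because our pointwise statement is stronger than theirs. It says that an algebraic complex is exact at every point of the scheme $\bZ$, including the generic points. Commutative algebra then gives exactness on every module supported on $\bZ$.

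Our first application is to the generalized doubling method. Here the hypothesis of Theorem~\ref{theorem A} is a short exercise in linear algebra (Lemma~\ref{lemma:doubling}), and it depends only on the complexified data. We obtain the exact multiplicity, the continuation and the functional equation for every real or complex classical group, including the unitary and quaternionic ones, and every $(k,c)$ representation. The other applications are global. The same hypothesis shows that the boundary orbits contribute nothing to a global integral. Theorem~\ref{theorem B} shows that a Fourier coefficient along an arbitrary unipotent subgroup vanishes, unless its character is the restriction of an element of the annihilator variety.

Several special cases were known. For Whittaker-type subgroups attached to a grading of $\fh$, the vanishing in Theorem~\ref{theorem B} goes back to Matumoto \cite{Mat}; see also \cite{GGS}. Gourevitch and Sayag \cite{GS} related distinction to annihilator varieties for spherical subgroups. The finiteness statement with $\fd^{\perp}$ in place of $\psi+\fd^{\perp}$ is due to Aizenbud and Gourevitch \cite{AG}. Continuation theorems were proved by Wallach \cite{Wal} for generalized Jacquet integrals, in \cite{BD,CD} for symmetric spaces, and by Li \cite{Li} for spherical prehomogeneous spaces. Chen and Sun \cite{CS} developed the homological form of Bruhat theory for finitely many orbits. Reduction modulo $p$ was applied to primitive ideals by Premet \cite{Pre}, and the support over the $p$-center was studied for $\mathcal{D}$-modules by Kontsevich \cite{Kon} and Bitoun \cite{Bit}. We borrow this technique from them.

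The results have two limitations. We prove nothing over non-archimedean fields. Also, although the poles in Theorem~\ref{theorem A} form a discrete set, we do not show that the values of $s$ where the isomorphism fails form a discrete set, only that they lie in $\K$. In both respects \cite{GK} says more about the groups treated there.

Section~\ref{preliminaries} fixes the notation. Theorems~\ref{theorem A} and \ref{theorem B} are proved in \S~\ref{uniqueness}, and the applications are in \S~\ref{applications}.

\tableofcontents

\section{Preliminaries}\label{preliminaries}

\subsection{The groups}
Bold letters denote algebraic groups and varieties, gothic letters denote complexified Lie algebras, and $\cU(\cdot)$ is the enveloping algebra. Let $\bH$ be a connected reductive group over $\R$. Groups over $\C$ are included by restriction of scalars. Let $H$ be a Lie group with a homomorphism to $\bH(\R)$ whose kernel is finite and central and whose image is open.

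Fix a parabolic subgroup $\bP<\bH$ with Levi part $\bM$, an algebraic character $\nu$ of $\bM$, and an algebraic subgroup $\bD<\bH$, all defined over $\R$. The preimages of their real points in $H$ are $P$, $M$ and $D$. Put $\bX=\bP\backslash\bH$ and $X=P\backslash H\subset\bX(\R)$.

Let $\chi:D\to\C^*$ be a continuous character. Over $\C$, the abelianization of $\bD^{\circ}$ is the product of a vector group and a torus. Therefore
\begin{align*}
d\chi=\psi+\sum_ia_i\,d\gamma_i,
\end{align*}
where $\psi$ is the differential of a homomorphism $\bD^{\circ}_{\C}\to\mathbf{G}_a$, the $\gamma_i$ form a basis of the algebraic characters of $\bD^{\circ}_{\C}$, and $a_i\in\C$.

\subsection{Representations}\label{representations}
Representations of reductive groups are Casselman--Wallach, in particular of finite length. Functionals are continuous and tensor products are completed.

Let $\rho$ be a representation of $M$, let $I\subset\cU(\fm)$ be its annihilator, and put $B=\cU(\fm)/I$. The annihilator variety $\cV=\cV(\rho)\subset\fm^*$ is the zero set of $\gr I$. It is contained in the nilpotent cone, because $I$ meets the center of $\cU(\fm)$ in an ideal of finite codimension. The field $\K$ is generated by the numbers $a_i$ and by the values of the infinitesimal characters of the constituents of $\rho$ on the cocharacters of a maximal torus of $\bM_{\C}$.

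Put $\rho_s=|\nu|^s\delta_P^{1/2}\rho$. The space $V(s,\rho)$ consists of the smooth functions $f$ on $H$ with $f(ph)=\rho_s(p)f(h)$ for $p\in P$. Restriction to a maximal compact subgroup identifies all these spaces with one Fr\'echet space $\cE$, on which $\fh$ acts by first order differential operators that are polynomial in $s$.

Let $\bZ\subset\bX_{\C}$ be a closed $\bD$-stable subvariety and $Z=X\cap\bZ$. Let $\cE^{\circ}\subset\cE$ be the closure of the space of sections vanishing near $Z$. It is the space of a representation $V^{\circ}(s,\rho)$ of $D$, and is stable under $\fh$ and under multiplication by $C^{\infty}(X)$. A family $\zeta_s$ of functionals on $\cE$ or $\cE^{\circ}$ is holomorphic if $\zeta_s(f)$ is holomorphic for each $f$. It is meromorphic if locally it is a holomorphic family divided by a nonzero holomorphic function.

\subsection{The moment map}
Regard $\cV$ and $d\nu$ as lying in $\fp^*$. For $x=\bP g\in\bX(\C)$, conjugation by $g$ carries them to $\cV_x\subset\fp_x^*$ and $d\nu_x\in\fp_x^*$, independently of the choice of $g$. Functionals on $\fp_x$ and $\fd$ have a common extension precisely when they agree on the intersection. Hence $x$ is $t$-relevant, in the sense of \eqref{eq:relevant}, if and only if
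\begin{align}\label{eq:relevant stabilizer}
\xi+t\,d\nu_x=\psi\quad\text{on }\fd\cap\fp_x,\qquad\text{for some }\xi\in\cV_x.
\end{align}

The \emph{asymptotic cone} $\AC(\Lambda)$ of a closed subvariety $\Lambda$ of a vector space is the zero set of the top degree parts of the polynomials vanishing on $\Lambda$. Equivalently, it is the fiber at $a=0$ of the closure of $\{(a\eta,a):\eta\in\Lambda,\,a\ne0\}$. A subvariety of the nilpotent cone is \emph{isotropic} if its intersection with each coadjoint orbit is isotropic. For a parabolic subgroup $\bQ$, let $\mu_{\bQ}:T^*(\bQ\backslash\bH)\to\fh^*$ be the moment map.

\begin{lemma}\label{lemma:isotropic}
If $\Lambda$ is a closed isotropic subvariety of the nilpotent cone of $\fh^*$, then $\mu_{\bQ}^{-1}(\AC(\Lambda))$ is isotropic.
\end{lemma}
\begin{proof}
The fibers of $\mu_{\bQ}$ are isotropic, because the Steinberg variety is a finite union of conormal bundles \cite[\S~3.3]{CG}, and they are orthogonal to the $\bH$-orbits. So over each coadjoint orbit, the symplectic form is the pullback of the Kirillov--Kostant form. It follows that images and preimages under $\mu_{\bQ}$ of isotropic subvarieties are isotropic. We must therefore show that $\AC(\Lambda)$ is isotropic.

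Let $\mu$ be the moment map for a Borel subgroup, and $\omega$ be the symplectic form. Let $Y$ be the closure of $\{(ay,a):y\in\mu^{-1}(\Lambda),\,a\ne0\}$ and $Y_0$ be its fiber at $a=0$. Then $\omega\wedge da$ vanishes on $Y$. On the normalization of $Y$, near a general point of a component of $\{a=0\}$, we have $a=u^m$ for a local coordinate $u$. Hence $\omega\wedge du=0$ there, and $\omega$ vanishes on $\{u=0\}$. Thus $Y_0$ is isotropic. Since $\mu$ is proper, $\mu(Y_0)=\AC(\Lambda)$.
\end{proof}

\section{Uniqueness results}\label{uniqueness}

\subsection{Outline of the proof of Theorem~\ref{theorem A}}
The following is the precise form of Theorem~\ref{theorem A}.

\begin{theorem}\label{theorem:main}
Assume one of the following, and define $\cB\subset\C$ accordingly.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item\label{case a} $\bZ$ has no $t$-relevant point with $t\ne0$, and $\cB=\K$.
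\item\label{case b} $\bZ$ has no $0$-relevant point, and $\cB=\emptyset$.
\end{enumerate}
Then:
\begin{enumerate}[leftmargin=*]
\item\label{part1} For $s\notin\cB$, the restriction $\Hom_D(V(s,\rho),\chi)\to\Hom_D(V^{\circ}(s,\rho),\chi)$ is bijective.
\item\label{part2} A holomorphic family $\zeta^{\circ}_s\in\Hom_D(V^{\circ}(s,\rho),\chi)$, defined on an open subset of $\C$, extends uniquely to a meromorphic family $\zeta_s\in\Hom_D(V(s,\rho),\chi)$. The poles of $\zeta_s$ belong to $\cB$.
\end{enumerate}
\end{theorem}

Uniqueness and existence of the extension are governed by $H^0$ and $H^1$ of $\fd$, with coefficients in the space of functionals supported on $Z$. We will show that all the cohomology of this space vanishes. In \S~\ref{reduction} we prove a vanishing theorem for the stabilizer of one point, in which $\rho$ is replaced by the algebra $B$. In \S~\ref{localization} we deduce from it the vanishing for all modules supported on $\bZ$, over a suitable ring of differential operators. The analysis is confined to \S~\ref{proof of main}.

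\subsection{Reduction modulo $p$}\label{reduction}
We first provide the reductions.

\begin{lemma}\label{lemma:specialization}
Let $S_0\subset S$ be finitely generated subrings of a field of characteristic $0$. There are a prime $p$ and a homomorphism $S\to\Fbar$ which maps $S_0$ into $\Fp$. If $s\in S$ is not in the fraction field of $S_0$, we may require in addition that the image of $s$ is not in $\Fp$.
\end{lemma}
\begin{proof}
We use the Chebotarev density theorem for arithmetic schemes \cite[Chapter~9]{Ser}: for any element $\sigma$ of the Galois group of a finite Galois extension of the fraction field of $S_0$, the closed points of $\operatorname{Spec}S_0$ with prime residue field and Frobenius conjugate to $\sigma$ are Zariski dense. The first assertion follows from this and Chevalley's theorem on the image of $\operatorname{Spec}S\to\operatorname{Spec}S_0$.

For the second, Chevalley's theorem gives $0\ne g\in S_0[s]$ such that every homomorphism $S_0[s][g^{-1}]\to\Fbar$ extends to $S$. If $s$ is transcendental over $S_0$, choose $S_0\to\Fp$ such that $g$ remains a nonzero polynomial, and send $s$ to an element outside $\Fp$ which is not one of its roots. If $s$ is algebraic, then after inverting an element of $S_0$ we may assume that $g$ is a unit and $S_0[s]=S_0[z]/(m)$, where $m$ is monic and irreducible, $\deg m>1$, and the discriminant of $m$ is a unit. Take $\sigma\ne1$ in the Galois group of $m$. At the corresponding points $m$ has a root outside $\Fp$, and we send $s$ to it.
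\end{proof}

Let $\Omega\supset\C$ be an algebraically closed field. In this subsection $\bM$, $\fm$, $I$, $B$ and $\cV$ are extended to $\Omega$, and we use the split model of $\bM$ over $\mathbb{Z}$. Choose the following elements of $I$.
\begin{itemize}[leftmargin=*]
\item A basis of a finite dimensional $\bM$-stable subspace that generates $I$.
\item Finitely many elements whose symbols $\phi_j$ generate $\gr I$.
\item Generators $z_j$ of the intersection of $I$ with the center of $\cU(\fm)$.
\end{itemize}
Fix a Borel subalgebra $\mathfrak{t}\oplus\mathfrak{n}$ of $\fm$, and a basis $(h_i)$ of the cocharacter lattice in $\mathfrak{t}$. On a highest weight vector of weight $\lambda$, the element $z_j$ acts by a polynomial $z_j(\lambda)$. These polynomials have finitely many common zeros, whose coordinates $\lambda(h_i)$ lie in $\K$. Let $S_0$ be a finitely generated ring containing these coordinates.

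Let $S\supset S_0$ be a sufficiently large finitely generated subring of $\Omega$. We take $S$ so that the chosen elements, the action of $\bM$ on the generators, and the expressions of the other elements through the generators are all defined over $S$. The generators then define an ideal $I_S\subset\cU(\fm_S)$, with quotient $B_S$. We also put in $S$ the coefficients of Nullstellensatz identities that express the location of the common zeros of the $z_j(\lambda)$, and we invert the small primes.

Call a homomorphism $S\to\Fbar$ \emph{admissible} if it maps $S_0$ into $\Fp$, and denote reduction along it by a bar. The algebra $\cU(\bar\fm)$ is finite over its $p$-center, the polynomial algebra generated by the elements $Y^p-Y^{[p]}$. Identify the maximal spectrum of the $p$-center with $\bar\fm^*$, by giving $Y^p-Y^{[p]}$ the value $\xi(Y)^p$ at $\xi$. A finitely generated $\cU(\bar\fm)$-module $N$ then has a closed support $\Supp N\subset\bar\fm^*$. The symbol of $Y^p-Y^{[p]}$ is $Y^p$, so that a good filtration of $N$ is also good over the $p$-center. Hence, as for any module over a polynomial ring,
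\begin{align}\label{eq:gr support}
\Supp\gr N=\AC(\Supp N).
\end{align}

\begin{lemma}\label{lemma:support}
For every admissible homomorphism, the polynomials $\bar\phi_j$ vanish on $\Supp\bar B$.
\end{lemma}
\begin{proof}
The set $\Supp\bar B$ is stable under $\bM(\Fbar)$. We claim that its points are nilpotent. Let $\xi$ be one of them. After a conjugation we may assume $\xi(\bar{\mathfrak{n}})=0$. Take a simple $\bar B$-module supported at $\xi$. Then $\bar{\mathfrak{n}}$ acts on it nilpotently, so it contains a highest weight vector, say of weight $\lambda$. Since $\bar z_j(\lambda)=0$ for all $j$, each $\lambda(h_i)$ is the image of an element of $S_0$, and so lies in $\Fp$. Because $h_i^{[p]}=h_i$,
\begin{align*}
\xi(h_i)^p=\lambda(h_i)^p-\lambda(h_i)=0.
\end{align*}
Thus $\xi$ vanishes on a Borel subalgebra, which proves the claim.

Nilpotent orbits are stable under scalars, as $p$ is large. Therefore $\Supp\bar B$ is a cone, and by \eqref{eq:gr support} it equals $\Supp\gr\bar B$. The polynomials $\bar\phi_j$ annihilate $\gr\bar B$.
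\end{proof}

Now let $\bR$ be a connected linear algebraic group over $\Omega$, with a homomorphism $\iota:\bR\to\bM$. We let $Y\in\fr$ act on $B$ by $b\mapsto-b\,\iota(Y)$. Let $\tau$ be a finite dimensional algebraic representation of $\bR$, and let
\begin{align*}
\theta=\psi+\sum_ia_i\,d\gamma_i-s\,d\nu.
\end{align*}
Here $\psi$ is the differential of a homomorphism $\bR\to\mathbf{G}_a$, the $\gamma_i$ and $\nu$ are algebraic characters of $\bR$, $a_i\in\K$, and $s\in\Omega$. For $t\in\Omega$ put
\begin{align*}
\Lambda_t=\{\xi\in\cV:\xi\circ\iota+t\,d\nu=\psi\}.
\end{align*}

\begin{proposition}\label{proposition:pointwise}
Assume either that $s\notin\K$ and $\Lambda_t=\emptyset$ for all $t\ne0$, or that $\Lambda_0=\emptyset$. Then $H_i(\fr,B\otimes\tau\otimes\theta)=0$ for all $i$.
\end{proposition}
\begin{proof}
Take $S_0$ to contain the $a_i$. In the first case take $S_0\subset\K$, and in the second take $s\in S_0$. Enlarge $S$ so that it contains $s$, the group $\bR$ has a smooth affine model over $S$, and $\iota,\tau,\psi,\gamma_i,\nu$ are defined over $S$.

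By the Nullstellensatz, the hypothesis is a polynomial identity. In the first case, it writes a power of $t$ as a combination of the $\phi_j(\xi)$ and the linear equations defining $\Lambda_t$. In the second case it writes $1$ in this way, with $t=0$. We put its coefficients in $S$.

The standard complex $C_{\bullet}(\fr_S,B_S\otimes\tau\otimes\theta)$ is a bounded complex of finitely generated left modules over the Noetherian ring $\cU(\fm_S)$. Apply generic freeness to the associated graded modules of its terms and of its homology. After inverting an element of $S$, all the terms and homology modules are free over $S$, and then homology commutes with every base change. So it suffices to prove the vanishing after one reduction.

Choose an admissible homomorphism by Lemma~\ref{lemma:specialization}, with $\bar s\notin\Fp$ in the first case. Define $t\in\Fbar$ by $t^p=\bar s^p-\bar s$. Then $t\ne0$ in the first case and $t=0$ in the second. We drop the bars on $\iota,\tau,\psi,\gamma_i,\nu$ and $\theta$.

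For $Y\in\bar\fr$, the element $z=Y^p-Y^{[p]}$ is central in $\cU(\bar\fr)$ and lies in the augmentation ideal. Hence the endomorphism it defines on any $\bar\fr$-module induces $0$ on homology. It is also primitive, so we can compute its action on each of the three tensor factors and add the results. On $\tau$ it acts by $0$, since $\tau$ is algebraic. On $\bar B$ it acts by $-(\iota(Y)^p-\iota(Y)^{[p]})$. Finally,
\begin{align*}
\psi(Y^{[p]})=0,\qquad d\gamma_i(Y^{[p]})=d\gamma_i(Y)^p,\qquad d\nu(Y^{[p]})=d\nu(Y)^p,\qquad\bar a_i^p=\bar a_i,
\end{align*}
so that on $\theta$ it acts by
\begin{align}\label{eq:p character}
\theta(Y)^p-\theta(Y^{[p]})=(\psi(Y)-t\,d\nu(Y))^p.
\end{align}

Consequently every point $\xi$ in the support of a homology module satisfies $\xi\circ\iota+t\,d\nu=\psi$. By Lemma~\ref{lemma:support} it also satisfies $\bar\phi_j(\xi)=0$ for all $j$. The reduction of the Nullstellensatz identity shows that there is no such point. A finitely generated module with empty support is $0$.
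\end{proof}

\subsection{Localization}\label{localization}
Assume \ref{case a} or \ref{case b} of Theorem~\ref{theorem:main}. In this subsection $s$ is a variable. Put
\begin{align*}
\Gamma=\C[s][(s-a)^{-1}:a\in\cB].
\end{align*}
Embed $\bX$ in a real projective space and remove the quadric $\sum z_i^2=0$. This leaves an affine open subset $\bX'$ containing $\bX(\R)$. Let $\cF=\C[\bX']\otimes\Gamma$, a Noetherian ring, and let $J\subset\cF$ be the ideal generated by the equations of $\bZ$. The Lie algebra $\fh$ acts on $\cF$ by derivations, and we form the smash product $\widetilde{\cA}=\cF\otimes\cU(\fh)$.

Let $I_s\subset\cU(\fp)\otimes\Gamma$ be the kernel of the homomorphism onto $B\otimes\Gamma$ given on $\fp$ by
\begin{align}\label{eq:twist}
Y\mapsto Y_{\fm}+s\,d\nu(Y)+\tfrac12d\delta_P(Y),
\end{align}
where $Y_{\fm}$ is the image of $Y$ in $\fm$. This ideal is $\bP$-stable, so it has a well defined transport $I_{s,x}\subset\cU(\fp_x)\otimes\Gamma$ to each point $x$. Let $\mathcal{J}\subset\widetilde{\cA}$ be the space of sections over $\bX'$ of the homogeneous bundle with fibers $I_{s,x}\cU(\fh)$.

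The space $\mathcal{J}$ is a two-sided ideal. Indeed, a section of $\{\fp_x\}$ induces the zero vector field, so that left multiplication by a section of $\{\cU(\fp_x)\}$ is computed pointwise. Hence $\mathcal{J}$ is the right ideal generated by the sections of $\{I_{s,x}\}$. It is stable under left multiplication by $\cF$, and by homogeneity under commutators with $\fh$.

Put $\cA=\widetilde{\cA}/\mathcal{J}$. As a left $\cF$-module it is the space of sections of a homogeneous bundle, with fibers
\begin{align}\label{eq:fiber}
(B\otimes\Gamma)\otimes_{\cU(\fp_x)}\cU(\fh).
\end{align}
These are free over $\Gamma$, so $\cA$ is flat over $\cF$.

We turn a right $\cA$-module $N$ into a left $\fd$-module by $Y\cdot n=n(d\chi(Y)-Y)$. We say that $N$ is \emph{supported on $\bZ$} if each of its elements is annihilated by a power of $J$, and use the same term for $\cF$-modules.

\begin{proposition}\label{proposition:localization}
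If $N$ is a right $\cA$-module supported on $\bZ$, then $H^i(\fd,N)=0$ for all $i$.
\end{proposition}
\begin{proof}
Let $C=C^{\bullet}(\fd,\cA)$. This is a bounded complex of free left $\cA$-modules, and therefore of flat $\cF$-modules. For any $N$, we have $C^{\bullet}(\fd,N)=N\otimes_{\cA}C$.

First we show that the fibers of $C$ over $\bZ$ are exact. Let $\fq\supset J$ be a prime ideal of $\cF$, and let $\Omega$ be an algebraic closure of its residue field $\kappa(\fq)$. We obtain a point $x\in\bZ(\Omega)$ and a value $s\in\Omega-\cB$. By \eqref{eq:fiber}, $\Omega\otimes_{\cF}C$ is the standard complex of $\fd$ with coefficients in
\begin{align*}
E=B_{\Omega}\otimes_{\cU(\fp_x)}\cU(\fh).
\end{align*}
Let $\bR$ be the identity component of the stabilizer of $x$ in $\bD_{\Omega}$, so that $\fr=\fd\cap\fp_x$. Let $E_j$ be the $\fd$-submodule of $E$ generated by the image of $B_{\Omega}\otimes\cU_j(\fh)$, where $\cU_j$ is the standard filtration. By the Poincar\'e--Birkhoff--Witt theorem and \eqref{eq:twist},
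\begin{align*}
E_j/E_{j-1}\cong\cU(\fd)\otimes_{\cU(\fr)}\bigl(B_{\Omega}\otimes\operatorname{Sym}^j(\fh/(\fp_x+\fd))\otimes\theta\bigr),\qquad\theta=d\chi-s\,d\nu_x-\tfrac12(d\delta_P)_x.
\end{align*}
By Poincar\'e duality and Shapiro's lemma, the cohomology of this module is, up to the numbering of the degrees,
\begin{align*}
H_{\bullet}(\fr,B_{\Omega}\otimes\tau\otimes\theta),\qquad\tau=\operatorname{Sym}^j(\fh/(\fp_x+\fd))\otimes\det\fd^*.
\end{align*}
The hypothesis on $\bZ$ says that a complex variety is empty, so it remains true over $\Omega$. In the form \eqref{eq:relevant stabilizer} it is the hypothesis of Proposition~\ref{proposition:pointwise}, and we conclude that this homology vanishes. Since $E$ is the union of the $E_j$, the complex $\Omega\otimes_{\cF}C$ is exact. Hence so is $\kappa(\fq)\otimes_{\cF}C$.

Next we show that $Q\otimes_{\cF}C$ is exact for every $\cF$-module $Q$ supported on $\bZ$. The class of modules $Q$ for which it is exact is closed under directed unions. By flatness, if it contains two terms of a short exact sequence then it contains the third. So it suffices to treat $Q=\cF/\fq$ for a prime $\fq\supset J$, and by Noetherian induction we may assume the result for all larger primes. Every finitely generated submodule of $\kappa(\fq)/(\cF/\fq)$ has a finite filtration with quotients $\cF/\fq'$, where $\fq'\supsetneq\fq$. Thus $\kappa(\fq)/(\cF/\fq)$ is in the class. So is $\kappa(\fq)$, by the first step, and therefore so is $\cF/\fq$.

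Finally, let $N$ be as in the statement, and consider the exact sequence of right $\cA$-modules
\begin{align*}
0\to N'\to N\otimes_{\cF}\cA\to N\to0.
\end{align*}
If $a\in\cA$ has order $l$, then $aJ^{m+l}\subset J^m\cA$. Hence the middle term is supported on $\bZ$, and so is $N'$. The standard complex of the middle term is $N\otimes_{\cF}C$, which is exact by the second step. Thus $H^i(\fd,N)\cong H^{i+1}(\fd,N')$. The result follows by descending induction on $i$, starting from $i>\dim\fd$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}\label{proof of main}
For $s\notin\cB$, the ring $\widetilde{\cA}$ acts on $\cE=V(s,\rho)$ and preserves $\cE^{\circ}$. If $x=Ph$ and $u\in\cU(\fp_x)$, then $(uf)(h)=\rho_s(\Ad(h)u)f(h)$. Therefore $\mathcal{J}$ acts by $0$, and $\cE^*$ is a right $\cA$-module. In the notation of \S~\ref{localization}, $H^0(\fd,\cE^*)$ is the space of $(\fd,d\chi)$-equivariant functionals.

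\begin{lemma}\label{lemma:finite order}
Let $q$ be a continuous seminorm on $\cE$. There is an integer $m$ such that every functional which is bounded by $q$ and vanishes on $\cE^{\circ}$ is annihilated by $J^m$.
\end{lemma}
\begin{proof}
Since $X$ is compact, $q$ is dominated by a seminorm involving derivatives of order at most some $l$. Let $g_i\in\C[\bX']$ generate $J$, and put $g=\sum_i|g_i|^2$. Choose $\beta\in C_c^{\infty}(\R)$ which equals $1$ near $0$. For $f\in J^{l+1}\cE$ and $\varepsilon>0$, we have $(1-\beta(g/\varepsilon^2))f\in\cE^{\circ}$. The derivatives of order $j$ of $\beta(g/\varepsilon^2)$ are $O(\varepsilon^{-j})$. On the support of this function, the derivatives of order $j\leq l$ of $f$ are $O(\varepsilon^{l+1-j})$. Hence $q(\beta(g/\varepsilon^2)f)\to0$ as $\varepsilon\to0$, and we can take $m=l+1$.
\end{proof}

To prove \eqref{part1}, fix $s\notin\cB$ and let $N\subset\cE^*$ be the annihilator of $\cE^{\circ}$. By the Hahn--Banach theorem, the sequence
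\begin{align*}
0\to N\to\cE^*\to(\cE^{\circ})^*\to0
\end{align*}
is exact. By Lemma~\ref{lemma:finite order} and Proposition~\ref{proposition:localization}, $H^0(\fd,N)=H^1(\fd,N)=0$. Hence every $(\fd,d\chi)$-equivariant functional $\zeta^{\circ}$ on $\cE^{\circ}$ has a unique $(\fd,d\chi)$-equivariant extension $\zeta$. If $\zeta^{\circ}$ is $(D,\chi)$-equivariant and $y\in D$, then $f\mapsto\chi(y)^{-1}\zeta(y\cdot f)$ is also such an extension, so it equals $\zeta$. This proves \eqref{part1}.

In \eqref{part2}, uniqueness follows from \eqref{part1} because $\cB$ is countable. We may therefore work on a small disc $\Delta$. By the Banach--Steinhaus theorem, $\zeta_s^{\circ}$ is bounded by a single continuous seminorm on a slightly larger disc. Extend its Taylor coefficients to $\cE$ by the Hahn--Banach theorem, preserving the Cauchy estimates. This gives a holomorphic family $\widetilde{\zeta}_s\in\cE^*$ on $\Delta$, which extends $\zeta_s^{\circ}$ and is bounded by a single continuous seminorm.

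Let $N_{\Delta}$ be the $\C[s]$-module of holomorphic families on $\Delta$ that vanish on $\cE^{\circ}$ and are bounded by a single continuous seminorm. It is torsion free. By Lemma~\ref{lemma:finite order}, $N_{\Delta}\otimes_{\C[s]}\Gamma$ is a right $\cA$-module supported on $\bZ$. The map $Y\mapsto Y\cdot\widetilde{\zeta}_s$ is a $1$-cocycle of $\fd$ with values in $N_{\Delta}$. By Proposition~\ref{proposition:localization}, it is the coboundary of an element $b(s)^{-1}n_s$, where $n_s\in N_{\Delta}$ and $b$ is a polynomial whose roots lie in $\cB$. Put
\begin{align*}
\zeta_s=\widetilde{\zeta}_s-b(s)^{-1}n_s.
\end{align*}
This is a $(\fd,d\chi)$-equivariant meromorphic extension of $\zeta_s^{\circ}$, with poles in $\cB$. It is $(D,\chi)$-equivariant for $s\notin\cB$ by the proof of \eqref{part1}, and then by continuity wherever it is holomorphic.\qed

\subsection{Proof of Theorem~\ref{theorem B}}\label{finite multiplicities}
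Take $\bP=\bM=\bH$, $\rho=\pi$ and $\nu=1$, so that $\bX$ is a point. If $\Lambda$ is empty, then \ref{case b} holds for $\bZ=\bX$. In this case $V^{\circ}=0$, and Theorem~\ref{theorem:main} gives $\Hom_D(\pi,\chi)=0$.

In general, every element of $\Hom_D(\pi,\chi)$ is annihilated by the right ideal
\begin{align*}
\mathfrak{a}=I+\sum_{Y\in\fd}(Y-d\chi(Y))\,\cU(\fh).
\end{align*}

\begin{proposition}\label{proposition:cone}
The zero set of $\gr\mathfrak{a}$ is contained in $\AC(\Lambda)$.
\end{proposition}
\begin{proof}
Put $N=\cU(\fh)/\mathfrak{a}$. Suppose that a polynomial $g$ vanishes on $\Lambda$, while its top degree part $\hat g$ does not vanish on $\Supp\gr N$. Choose $S_0\subset S$ as in the proof of Proposition~\ref{proposition:pointwise}, for $\bR=\bD^{\circ}_{\C}$ and $\theta=d\chi$, and define $N_S$ by the same generators of $\mathfrak{a}$. We may assume that some coefficient of $\hat g$ is a unit of $S$, and that a power of $g$ is a combination over $S$ of the $\phi_j$ and the linear equations $\eta|_{\fd}=\psi$. By generic freeness, we may also assume that the graded pieces of $\gr N_S$ and the nonzero module $(\gr N_S)[\hat g^{-1}]$ are free over $S$. Then $\gr$ commutes with reduction, and after an admissible reduction $\hat g$ still does not vanish on $\Supp\gr\bar N$.

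On the other hand, for $Y\in\bar\fd$ the central element
\begin{align*}
(Y-\theta(Y))^p-(Y^{[p]}-\theta(Y^{[p]}))=Y^p-Y^{[p]}-\psi(Y)^p
\end{align*}
annihilates $\bar N$; here we used \eqref{eq:p character}. Together with Lemma~\ref{lemma:support}, this shows that $g$ vanishes on $\Supp\bar N$. This contradicts \eqref{eq:gr support}.
\end{proof}

Assume that $\Lambda$ is isotropic. This is the case if it is a finite union of $\bD$-orbits, because $\psi$ vanishes on $[\fd,\fd]$. Passing to the constituents of $\pi$, we may assume that $\pi$ is irreducible. By Casselman's theorem, it is then a quotient of a representation induced from a finite dimensional representation of a minimal parabolic subgroup $Q$.

Thus $\Hom_D(\pi,\chi)$ embeds in the space of distribution sections of an analytic vector bundle on $Q\backslash H$ that are annihilated by $\mathfrak{a}$. An element $u\in\mathfrak{a}$ acts by a differential operator whose principal symbol is the scalar function $\gr(u)\circ\mu_{\bQ}$. By Proposition~\ref{proposition:cone}, the characteristic variety of this system lies in $\mu_{\bQ}^{-1}(\AC(\Lambda))$. So by Lemma~\ref{lemma:isotropic} the system is holonomic. By a theorem of Kashiwara \cite[Chapter~5]{Kas}, a holonomic system on a compact real analytic manifold has a finite dimensional space of distribution solutions.\qed

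\section{Applications}\label{applications}

\subsection{Local functional equations}
Assume that $\chi$ is unitary on unipotent subgroups, and that $X-Z$ is the union of finitely many open orbits $x_iD$, where $x_i=Ph_i$. Let $D_i$ be the stabilizer of $x_i$ in $D$. It acts on the space of $\rho$ by $y\mapsto\rho_s(h_iyh_i^{-1})$. Put
\begin{align*}
\mathcal{H}_i(s)=\Hom_{D_i}(\rho_s,\chi\,\delta_{D_i}\delta_D^{-1}).
\end{align*}
The space $V^{\circ}(s,\rho)$ is the space of Schwartz sections over $X-Z$. By Frobenius reciprocity for Schwartz induction \cite[\S~6]{CS},
\begin{align}\label{eq:Frobenius}
\Hom_D(V^{\circ}(s,\rho),\chi)\cong\bigoplus_i\mathcal{H}_i(s),
\end{align}
where $\lambda\in\mathcal{H}_i(s)$ corresponds to the integral
\begin{align}\label{eq:integral}
Z(s,\lambda,f)=\int_{D_i\backslash D}\lambda(f(h_iy))\,\chi(y)^{-1}\,dy.
\end{align}

\begin{corollary}\label{coro:functional equation}
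Assume \ref{case a} or \ref{case b} of Theorem~\ref{theorem:main}.
\begin{enumerate}[leftmargin=*]
\item For $s\notin\cB$, $\Hom_D(V(s,\rho),\chi)\cong\bigoplus_i\mathcal{H}_i(s)$.
\item Suppose that $|\nu|$ is trivial on each $h_iD_ih_i^{-1}$, so that $\mathcal{H}_i=\mathcal{H}_i(s)$ is independent of $s$. For $\lambda\in\mathcal{H}_i$, the integral \eqref{eq:integral} extends from $V^{\circ}(s,\rho)$ to a meromorphic family in $\Hom_D(V(s,\rho),\chi)$, defined on $\C$, with poles in $\cB$. This family equals the integral at every $s\notin\cB$ where the latter converges absolutely for all $f$.
\item Suppose in addition that $\bigoplus_i\mathcal{H}_i=\C\lambda\ne0$. For any meromorphic family $Z^*(s,\cdot)$ in $\Hom_D(V(s,\rho),\chi)$, there is a meromorphic function $\gamma(s)$ such that $Z^*(s,f)=\gamma(s)Z(s,\lambda,f)$ for all $f$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first part follows from Theorem~\ref{theorem:main} and \eqref{eq:Frobenius}. For a Schwartz section, \eqref{eq:integral} converges locally uniformly in $s$, so it defines an entire family on $\cE^{\circ}$, which we extend by Theorem~\ref{theorem:main}. If the integral converges absolutely on all of $\cE$, then it is continuous by the Banach--Steinhaus theorem, and by uniqueness it equals the extension. For the last part, the two functionals are proportional for all $s\notin\cB$ away from the poles of $Z^*$. The factor is their quotient at a fixed section, and so it is meromorphic.
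\end{proof}

In practice $Z^*$ is a second integral composed with an intertwining operator.

\begin{example}\label{example:symmetric}
Let $\bD$ be the group of fixed points of an involution $\sigma$, and let $\nu$ be strictly dominant for $\bP$. Identify $\fh^*$ with $\fh$ by an invariant form preserved by $\sigma$. If $\eta$ satisfies \eqref{eq:relevant} with $t\ne0$, then $\sigma\eta=-\eta$, and $\fp_x$ is the sum of the eigenspaces with nonnegative eigenvalues of the semisimple part of $t^{-1}\operatorname{ad}\eta$. Hence $\sigma\fp_x$ is opposite to $\fp_x$, which means that the orbit of $x$ is open. Thus Corollary~\ref{coro:functional equation} applies for every $\rho$, with $\bZ$ the complement of the open orbit. This is the setting of \cite{BD,CD}.
\end{example}

\subsection{The generalized doubling method}
We recall the setup of \cite{CFGK,Cai}. Let $W$ be a $c$-dimensional space over $\R$, $\C$ or the quaternions. It carries either no form, or a nondegenerate form which is hermitian or skew-hermitian with respect to an involution of the scalars, possibly trivial. Let $\bG$ be the identity component of its automorphism group, as a real algebraic group. Fix $k\geq1$ and put
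\begin{align*}
\W=\bigoplus_{|i|<k}\W_i,\qquad\W_0=W_1\oplus W_2,
\end{align*}
where $W_1$, $W_2$ and the $\W_i$ for $i\ne0$ are copies of $W$. If there is a form, we give $W_1$ this form and $W_2$ its negative, and we pair $\W_i$ with $\W_{-i}$ by $(-1)^i$ times the form. Let $\bH_0$ be the group attached to $\W$ in the way $\bG$ is attached to $W$.

Let $e\in\fh_0$ annihilate $W_2$ and be given on the other summands by the chain of identity maps
\begin{align*}
\W_{1-k}\to\cdots\to\W_{-1}\to W_1\to\W_1\to\cdots\to\W_{k-1},
\end{align*}
followed by $0$. Let $\bQ$ be the stabilizer of the flag $(\W_{\leq i})_i$, and $\bU$ be its unipotent radical. Let $\psi_U$ be the character of $U$ with differential $Y\mapsto\sqrt{-1}\tr_{\R}(eY)$. The group $\bG\times\bG$ centralizes $e$; the second copy acts on $W_2$, and the first acts on all the other summands. Put $\bD=\bU\rtimes(\bG\times\bG)$ and extend $\psi_U$ trivially to $D$.

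Let $\bP_0$ be the stabilizer of $L_0=W^{\triangle}\oplus\W_{>0}$, where $W^{\triangle}\subset\W_0$ is the diagonal. If there is a form, the Levi part is $\GL(L_0)$ and we take $\nu=\det_{\R}$. Otherwise it is $\GL(L_0)\times\GL(\W/L_0)$, and $\nu$ is the quotient of the two determinants. Let $\rho$ be a representation of the Levi part such that
\begin{align}\label{eq:kc}
\cV(\rho)\subset\{Y:Y^k=0\}.
\end{align}
This holds for the finite length $(k,c)$ representations of \cite{GK}. Let $\pi_1$ and $\pi_2$ be representations of $G$. We apply Theorem~\ref{theorem:main} with
\begin{align*}
\bH=\bH_0\times\bG\times\bG,\qquad\bP=\bP_0\times\bG\times\bG,
\end{align*}
the inducing representation $\rho\otimes\pi_1\otimes\pi_2$, and the diagonal embedding of $\bD$. The points of $\bX$ are subspaces $L\subset\W$. Let $\bX^{\circ}$ consist of the subspaces that are complementary to both $\W_{<0}+W_1$ and $\W_{<0}+W_2$, and put $\bZ=\bX-\bX^{\circ}$.

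\begin{lemma}\label{lemma:doubling}
If $t\ne0$, every $t$-relevant point belongs to $\bX^{\circ}$.
\end{lemma}
\begin{proof}
The complexified data are a product of one or two data of the same kind over $\C$, with either no form or a bilinear form. We treat one factor. Identify the Lie algebras with their duals using the trace form, and rescale. Then \eqref{eq:relevant} and \eqref{eq:kc} provide $\xi\in e+\fq$ and $u\ne0$ such that
\begin{align*}
\xi L\subset L,\qquad(\xi-u)^kL=0,\qquad(\xi+u)^k\W\subset L.
\end{align*}
Moreover, the block $\xi_{22}:W_2\to W_2$ of $\xi$ is nilpotent, because it is a multiple of an element of $\cV(\pi_2)$.

Put $n=\xi-u$, and note that $n-e$ does not raise degrees. Since $e^k$ is injective on $\W_{<0}$ and $n^kL=0$, looking at the component of highest degree gives $L\cap\W_{<0}=0$. Hence
\begin{align*}
L_2=L\cap(\W_{<0}+W_2)
\end{align*}
projects injectively to $W_2$. For $v\in L_2$ we have $nv\in L\cap\W_{\leq0}$. The $W_1$-component of $nv$ is $0$, because $n^{k-1}(nv)=0$ and $e^{k-1}$ is injective on $W_1$. Thus $nL_2\subset L_2$.

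The projection $L_2\to W_2$ intertwines $\xi$ with $\xi_{22}$, since $\xi\W_{<0}\subset\W_{<0}+W_1$. If $L_2\ne0$, it follows that $u$ is an eigenvalue of $\xi_{22}$, which is impossible. So $L_2=0$, and by dimensions $L$ is complementary to $\W_{<0}+W_2$. The same argument, applied to the transpose of $\xi$ and the annihilator of $L$ in $\W^*$, shows that $L$ is complementary to $\W_{<0}+W_1$.
\end{proof}

A real point $L\in\bX^{\circ}$ contains a complement of $\W_{\leq0}$, which can be moved to $\W_{>0}$ by $U$. Then $L$ is the sum of $\W_{>0}$ and the graph of an element of $G$. So $X-Z$ is the $D$-orbit of $L_0$. The stabilizer of $L_0$ is $(U\cap P_0)\rtimes G^{\triangle}$, and $|\nu|$ and all the modulus characters are trivial on it. Corollary~\ref{coro:functional equation} now gives the following.

\begin{theorem}\label{theorem:doubling}
Assume \eqref{eq:kc}, and let $\K$ be generated by the infinitesimal characters of $\rho$, $\pi_1$ and $\pi_2$. For every $s\notin\K$,
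\begin{align*}
\Hom_D(V(s,\rho)\otimes\pi_1\otimes\pi_2,\psi_U)\cong\Hom_{(U\cap P_0)\rtimes G^{\triangle}}(\rho\otimes\pi_1\otimes\pi_2,\psi_U).
\end{align*}
The doubling integral \eqref{eq:integral} attached to any element of the right hand side extends to a meromorphic family of continuous functionals, with poles in $\K$.
\end{theorem}

The space $\Hom_{U\cap P_0}(\rho,\psi_U)$ is the space of $(k,c)$ functionals of $\rho$. Suppose that it is one-dimensional, so that these functionals transform under $G^{\triangle}$ by a character $\chi_0$. Then the right hand side above is $\Hom_G(\chi_0\pi_1,\pi_2^{\vee})$. If $\pi_1$ is irreducible and $\pi_2^{\vee}=\chi_0\pi_1$, this space is one-dimensional, and Corollary~\ref{coro:functional equation} gives the functional equation that defines the $\gamma$-factor.

\subsection{Global unfolding and Fourier coefficients}
Let $F$ be a number field with ring of adeles $\A$. Suppose now that $\bH$, $\bP$, $\bD$, $\bZ$ and $\nu$ are defined over $F$, and that $\bD$ is unimodular. Let $\chi$ be a character of $[\bD]=\bD(F)\backslash\bD(\A)$, and let $\rho$ be an irreducible representation of $\bM(\A)$ on a space of smooth automorphic forms. Regard a standard section $f$ of the induced representation as a complex valued function $f(s,h)$. The global integral is
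\begin{align}\label{eq:global}
\int_{[\bD]}\ \sum_{\gamma\in\bP(F)\backslash\bH(F)}f(s,\gamma y)\,\chi(y)^{-1}\,dy.
\end{align}
Assume that the sum and integral converge jointly and absolutely for all smooth $f$, locally uniformly in a right half plane.

\begin{corollary}
If the local data at one archimedean place $v$ satisfy \ref{case a} or \ref{case b} of Theorem~\ref{theorem:main}, then the contribution of each $\bD(F)$-orbit in $\bZ(F)$ to \eqref{eq:global} is $0$.
\end{corollary}
\begin{proof}
Fix the components of $f$ away from $v$. The contribution is a $(\bD(F_v),\chi_v)$-equivariant functional on $V(s,\rho_v)$, which is continuous by the Banach--Steinhaus theorem. It vanishes on $V^{\circ}(s,\rho_v)$, because only the values of $f_v$ over $\bZ(F_v)$ occur in it. By Theorem~\ref{theorem:main} it is $0$ for all $s$ outside a countable set, and then by continuity throughout the half plane.
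\end{proof}

By Lemma~\ref{lemma:doubling}, this applies to the doubling integrals whenever \eqref{eq:kc} holds at one archimedean place. Our last statement concerns the Fourier coefficients that arise in an unfolding. It does not require the subgroup to be attached to a nilpotent orbit or a grading.

\begin{corollary}
Let $\pi$ be an irreducible representation of $\bH(\A)$ on a space of smooth automorphic forms. Let $\mathbf{V}<\bH$ be any unipotent $F$-subgroup, and $\psi_V$ be a character of $[\mathbf{V}]$. If
\begin{align*}
\int_{[\mathbf{V}]}\varphi(y)\,\psi_V(y)^{-1}\,dy\ne0
\end{align*}
for some $\varphi\in\pi$, then at every archimedean place $v$, the differential of $\psi_{V,v}$ is the restriction of an element of $\cV(\pi_v)$.
\end{corollary}
\begin{proof}
The integral gives a nonzero element of $\Hom_{\mathbf{V}(F_v)}(\pi_v,\psi_{V,v})$. Apply Theorem~\ref{theorem B}.
\end{proof}

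\end{document}
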